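\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathfrak{C}}

\title{Quasi-isometries between Higman--Thompson groups\\ and between their braided versions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Higman--Thompson groups $V_{n,r}$ and $V_{m,s}$ are quasi-isometric whenever $n-1$ and $m-1$ have the same prime divisors and $r\equiv s$ modulo each of these primes. The same holds for the braided groups $BV_{n,r}$, and for the infinitely braided groups $BV_{n,r}(H)$ with $H$ generated by the full twist. For example, $V_3,V_5,V_9,V_{17},\dots$ lie in one quasi-isometry class, although no two of them are commensurable. The condition on prime divisors is optimal for the kind of quasi-isometry that we construct.

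\medskip
{\footnotesize
\noindent\emph{2020 Mathematics Subject Classification. 20F65, 20F36, 20F69.}

\noindent\emph{Key words. Thompson groups, braid groups, quasi-isometries, strand diagrams.}}
\end{abstract}

\section{Introduction}

This article is about the large-scale geometry of the Higman--Thompson groups and their braided relatives. The groups $V_{n,r}$, for $n\geq2$ and $r\geq1$, were introduced by \citet{Higman}. We write $V_n$ for $V_{n,1}$, so that $V_2$ is Thompson's group $V$. \citet{Brin} and \citet{Dehornoy} built a braided version of $V$. \citet{AC} extended it to a family $BV_{n,r}(H)$, where $H$ is a subgroup of the braid group $\mathcal B_n$, and proved that these groups are finitely generated when $H$ is. Their higher finiteness properties were determined by \citet{SW}; see also \citet{SZ}. Since the groups have word metrics, one would like to know how much of the parameters $n$ and $r$ the metric remembers.

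\medskip

The algebraic structure of $V_{n,r}$ remembers $n$. Its commutator subgroup is simple and has index $\gcd(2,n-1)$. By \citet{Higman} and \citet{Pardo}, the commutator subgroups of $V_{n,r}$ and $V_{m,s}$ are isomorphic if and only if $n=m$ and $\gcd(n-1,r)=\gcd(n-1,s)$. Hence groups of different arities are not even commensurable. There are many embeddings between them \citep{Higman,Birget}, and the related groups $F_n$ embed quasi-isometrically in one another \citep{BCS}. However, as far as we know, the existence of a quasi-isometry had not been decided for any two groups $V_{n,r}$, or any two groups $BV_{n,r}$, of different arities.

We show that the metric forgets a great deal. Let $Z_n\leq\mathcal B_n$ be generated by the full twist.

\begin{theorem}\label{thm:main}
Let $n,m\geq2$ and $r,s\geq1$. Suppose that $n-1$ and $m-1$ have the same prime divisors, and that $r\equiv s$ modulo each of these primes. Then each of the following is a pair of bi-Lipschitz equivalent groups:
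\[
V_{n,r}\ \text{ and }\ V_{m,s};\qquad BV_{n,r}\ \text{ and }\ BV_{m,s};\qquad BV_{n,r}(Z_n)\ \text{ and }\ BV_{m,s}(Z_m).
\]
\end{theorem}

\begin{corollary}\label{cor:main}
For $n\geq3$, the quasi-isometry class of $V_{n,r}$ contains infinitely many pairwise non-commensurable Higman--Thompson groups. For instance, the finitely presented simple groups $V_4,V_{10},V_{28},\dots,V_{3^k+1},\dots$ are pairwise non-isomorphic and bi-Lipschitz equivalent. Moreover, let $\rho$ be the product of the primes dividing $n-1$. Then the quasi-isometry class of $V_{n,r}$ depends only on $\rho$ and $\gcd(r,\rho)$.
\end{corollary}

To prove the theorem, we label the strands of a diagram by the subtrees that hang from them. This gives a presentation with infinitely many letters, which we rewrite by uniformly bounded Tietze moves until $n$-ary splittings have become $m$-ary ones. The language comes from diagram groups \citep{GS}, strand diagrams \citep{BM,AC} and the monoidal description of Thompson's groups \citep{Brin,FL}. The rewriting leaves several ways of merging the same strands, and we remove this excess with Hall's marriage theorem. The use of that theorem in non-amenable spaces is due to \citet{DSS} and \citet{Whyte}. A similar condition on prime divisors appears for lamplighters over non-amenable groups in \citet{GT}.

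We do not prove a converse to Theorem~\ref{thm:main}. We do show that bounded rewriting cannot change the set of primes (Proposition~\ref{prop:sharp}), so it cannot relate $V_2$ to $V_3$. Our proof permutes strands, and it says nothing about $F_n$ or $T_n$.

\medskip

In Section~\ref{sec:groups} we recall the groups and define splitting systems. Section~\ref{sec:rewriting} develops the rewriting tools. In Section~\ref{sec:qi} we use them to change the arity.

\section{The groups and their groupoids}\label{sec:groups}

\subsection{Descriptions of $V_{n,r}$, $BV_{n,r}$ and $BV_{n,r}(Z_n)$}

An element of $BV_{n,r}(H)$ is represented by two forests of $r$ finite $n$-ary trees, a braid joining their leaves, and a label in $H$ on each strand. Representatives are identified under \emph{expansion}. This adds a caret at both ends of a strand with label $h$, and replaces the strand by $n$ strands that are braided by $h$ and all have label $h$. For trivial $H$ we get $BV_{n,r}$. For $H=Z_n$ we get the oriented ribbon Higman--Thompson group of \citet{SW}. Using permutations in place of labelled braids gives $V_{n,r}$.

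We fix one of these three families and denote its members by $G_{n,r}$. They are finitely generated \citep{Higman,AC} and contain non-abelian free groups.

If the two forests may have different numbers of roots, we obtain a groupoid $\G_n$. Its objects are the natural numbers, and $G_{n,r}$ is the automorphism group of $r$. Two positive integers are isomorphic in $\G_n$ exactly when they are congruent modulo $n-1$. In particular, $G_{n,r}\cong G_{n,s}$ in that case.

Juxtaposition makes $\G_n$ a strict monoidal groupoid. It is symmetric, braided or balanced, according to the family. Here \emph{balanced} means braided, with a natural twist $\theta$ such that $\theta_{u\otimes v}=\gamma_{v,u}\gamma_{u,v}(\theta_u\otimes\theta_v)$, where $\gamma$ is the braiding. From now on, \emph{monoidal} means strict monoidal with this extra structure, and monoidal functors preserve it.

As a monoidal groupoid, $\G_n$ is freely generated by the object $1$ and an isomorphism $1\to n$. Indeed, naturality lets us write any morphism of the free groupoid as a forest, followed by a labelled braid, followed by an inverse forest, and it implies the expansion rule. This is the description by braided diagrams in \citet[Section~3]{AC}.

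\subsection{Splitting systems}

Fix a Cantor set $\CC$, linearly ordered so that every non-empty clopen subset has a least element.

\begin{definition}
Let $X$ be a non-empty set of \emph{letters}, each with a non-empty clopen \emph{support} $\supp x\subseteq\CC$. A \emph{word} is a non-empty finite sequence of letters with pairwise disjoint supports. Its support is the union of these.

We call $X$ a \emph{splitting system} if each letter $x$ is given a word $\ch(x)$ of \emph{children}, with the same support as $x$. The \emph{multiplicity} of a word $w$ is the number of letters $x$ with $\ch(x)=w$. We require the lengths of the words $\ch(x)$, and the multiplicities, to be uniformly bounded.

The system is \emph{$k$-ary} if the words of positive multiplicity are exactly the words of length $k$. It is a \emph{Cantor system} of arity $k$ if, in addition, these multiplicities all equal $1$.
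\end{definition}

\noindent\textbf{Example.} Let $\CC_n=\{0,\dots,n-1\}^{\mathbb N}$, and let $\CC$ be the union of $r$ copies of $\CC_n$, ordered lexicographically. A \emph{cone} is the set of points in one copy that have a given prefix. Let $J_{n,r}$ be the set of injections $x\colon\CC_n\to\CC$ defined by finitely many prefix replacements. The support of $x$ is its image, and its children are the $n$ maps $\xi\mapsto x(i\xi)$. Any $n$ such maps with disjoint images can be glued in exactly one way. So $J_{n,r}$ is a Cantor system of arity $n$.

\medskip

For a splitting system $X$, let $\G(X)$ be the monoidal groupoid freely generated by the letters and by isomorphisms $\sigma_x\colon x\to\ch(x)$. Its morphisms are products of \emph{moves}:
\begin{itemize}
\item \emph{splitting} a letter $x$ into $\ch(x)$, or \emph{merging} a subword $\ch(x)$ into $x$;
\item crossing two consecutive letters;
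\item in the balanced case, twisting a letter.
\end{itemize}
Moves take words to words and preserve their supports. The number of moves starting at a word is bounded in terms of its length.

A family of morphisms is \emph{bounded} if their sources have bounded length and each is a product of a bounded number of moves. We use the same terms in $\G_n$, where bounded families are finite.

\section{Rewriting splitting systems}\label{sec:rewriting}

\subsection{Equivalences}

\begin{definition}
An \emph{equivalence} between splitting systems $X$ and $Y$ consists of monoidal functors $\Phi\colon\G(X)\to\G(Y)$ and $\Psi\colon\G(Y)\to\G(X)$, and monoidal natural isomorphisms $\eta\colon\mathrm{id}\to\Psi\Phi$ and $\varepsilon\colon\mathrm{id}\to\Phi\Psi$. The functors must send each letter to a word with the same support. The families $\Phi(\sigma_x)$, $\Psi(\sigma_y)$, $\eta_x$ and $\varepsilon_y$, indexed by letters, must be bounded.
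\end{definition}

Such functors take bounded families to bounded families, so equivalences can be composed.

\begin{proposition}\label{prop:qi}
Let $X$ and $Y$ be equivalent Cantor systems of arities $n$ and $m$. Let $w$ be a word of $X$, and put $r=|w|$ and $s=|\Phi w|$. Then $G_{n,r}$ and $G_{m,s}$ are quasi-isometric.
\end{proposition}

\begin{proof}
Forgetting the letters gives functors $\G(X)\to\G_n$ and $\G(Y)\to\G_m$, both denoted by $\pi$. Since the systems are Cantor, a move starting at $|u|$ has exactly one lift starting at the word $u$. The defining relations lift as well. Hence every morphism $g$ starting at $|u|$ has a unique lift $g_u$ starting at $u$.

For each positive $j\equiv r\pmod{n-1}$, fix a morphism $j\to r$ in $\G_n$. Do the same for $s$ in $\G_m$. We write $\tau$ for whichever of these morphisms makes a formula meaningful. Define $f\colon G_{n,r}\to G_{m,s}$ and $f'\colon G_{m,s}\to G_{n,r}$ by
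\[
f(g)=\tau\,\pi\big(\Phi(g_w)\big),\qquad f'(h)=\tau\,\pi\big(\Psi(h_{\Phi w})\,\eta_w\big).
\]
Only finitely many morphisms $\tau$ occur, because $\Phi$ and $\Psi$ send letters to words of bounded length.

We use right-invariant word metrics. Let $a$ be a generator of $G_{n,r}$, and suppose that $g_w$ ends at $u$. Then $(ag)_w=a_ug_w$, so
\[
f(ag)f(g)^{-1}=\tau\,\pi\big(\Phi(a_u)\big)\,\tau^{-1}.
\]
This element ranges over a finite set. Thus $f$ is Lipschitz, and so is $f'$.

The lift of $f(g)$ at $\Phi w$ is $\tau_{\Phi u}\Phi(g_w)$. By naturality of $\eta$,
\[
f'f(g)=\tau\,\pi\big(\Psi(\tau_{\Phi u})\,\eta_u\big)\,g,
\]
which is at bounded distance from $g$. In the same way, $ff'(h)$ is at bounded distance from $hh_0$, where $h_0=\pi\big(\varepsilon_{\Phi w}^{-1}\Phi(\eta_w)\big)$ is fixed. So $f$ is a quasi-isometric embedding with coarsely dense image.
\end{proof}

\subsection{Exchange and elimination}

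All our equivalences are built from two operations.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $S\subseteq X$, and let $\mu_x\colon\ch(x)\to w_x$, for $x\in S$, be morphisms. Suppose that they are products of boundedly many moves, none of which splits or creates a letter of $S$. Then replacing $\ch(x)$ by $w_x$, for all $x\in S$, gives an equivalent system.
\end{lemma}

\begin{proof}
Each $x\in S$ is reached from $w_x$ by boundedly many moves of $X$. So the new multiplicities are bounded. The products $\mu_x$ make sense in both groupoids. Let $\sigma'_x$ denote the new generators. The assignments $\sigma_x\mapsto\mu_x^{-1}\sigma'_x$ and $\sigma'_x\mapsto\mu_x\sigma_x$, which fix the letters and all other generators, define mutually inverse functors.
\end{proof}

\begin{lemma}[Elimination]\label{lem:elim}
Let $S\subseteq X$. Suppose that the sequences of letters of $S$ in which each term is a child of the previous one have bounded length. For a word $w$, let $\overline w$ be obtained by splitting letters of $S$ until none remains. Then $X\setminus S$, with children $\overline{\ch(x)}$, is a system equivalent to $X$.
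\end{lemma}

\begin{proof}
Lengths and multiplicities remain bounded, as before. Let $\eta_w\colon w\to\overline w$ be the product of the splittings. Define $\Phi$ by $w\mapsto\overline w$, sending $\sigma_x$ to the identity if $x\in S$ and to the new generator $\sigma'_x$ otherwise. Let $\Psi$ be the inclusion on letters, with $\Psi(\sigma'_x)=\eta_{\ch(x)}\sigma_x$. Then $\Phi\Psi$ is the identity, and $\eta$ is a natural isomorphism from the identity to $\Psi\Phi$.
\end{proof}

\subsection{Changing multiplicities}

Let $\Gamma$ be a graph of bounded degree, not necessarily connected. For a set $F$ of vertices, let $F^{+D}$ be its closed $D$-neighbourhood. We call $\Gamma$ \emph{expanding} if there is $\delta>0$ with $|F^{+1}|\geq(1+\delta)|F|$ for all finite $F$. The next lemma is standard; compare \citet{DSS} and \citet{Whyte}.

\begin{lemma}\label{lem:hall}
Let $\Gamma$ be expanding. Let $f\colon I\to\Gamma$ and $g\colon J\to\Gamma$ be maps to the vertex set, with uniformly bounded fibres and coarsely dense images. Then there is a bijection $b\colon I\to J$ such that the distance from $f(i)$ to $g(b(i))$ is uniformly bounded.
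\end{lemma}

\begin{proof}
Let $K$ bound the fibres, and let both images be $D_0$-dense. For a finite $I'\subseteq I$, the set $f(I')^{+D}$ has at least $(1+\delta)^D|I'|/K$ vertices. Each is within $D_0$ of some $g(j)$, and each $j$ serves a bounded number of vertices. So if $D$ is large, independently of $I'$, at least $|I'|$ elements $j$ have $g(j)\in f(I')^{+(D+D_0)}$. The same holds with $I$ and $J$ interchanged. Hall's theorem for locally finite bipartite graphs and the Schr\"oder--Bernstein argument give a perfect matching.
\end{proof}

If $\Gamma$ is not expanding, choose finite sets $F_i$ with $|F_i^{+1}|/|F_i|\to1$. Let $\nu(E)$ be the limit of $|E\cap F_i|/|F_i|$ along a non-principal ultrafilter. This is a finitely additive probability measure on the vertices. Suppose that $T(u,v)\geq0$ is bounded and vanishes when $u$ and $v$ are far apart. Counting in $F_i$ gives the mass transport identity
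\begin{equation}\label{eq:mtp}
\int\sum_vT(u,v)\,d\nu(u)=\int\sum_uT(u,v)\,d\nu(v).
\end{equation}
In particular, a set within bounded distance of a null set is null.

\medskip

Now fix a finitely additive function $\kappa$ from the clopen subsets of $\CC$ to some group $\mathbb Z/q$. The \emph{class} of a letter or word is the value of $\kappa$ on its support. Moves preserve the class of a word.

\begin{definition}
A bounded function $c$ with positive integer values, on a set of words of length $k\geq3$, is \emph{admissible} if it satisfies one of the following conditions.
\begin{itemize}
\item[(A1)] We have $c(u,x,y)\leq\frac32\,c(u,x',y')$ whenever both sides are defined. Here $u$ has length $k-2$, and $x,y,x',y'$ are letters.
\item[(A2)] There is $C$ such that $c(w)=C$ if the letters of $w$ have classes $(2-k,1,\dots,1)$, and $c(w)=1$ otherwise. We call words with these classes \emph{special}. They have class $1$.
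\end{itemize}
\end{definition}

Suppose that the letters of a system are coloured red ($R$) and blue ($B$). The \emph{pattern} of a word is its sequence of colours. We say that a colour \emph{has rule} $(P,c)$ if its letters have children only of pattern $P$, and each word $w$ of pattern $P$ equals $\ch(x)$ for exactly $c(w)\geq1$ letters $x$ of that colour.

The following lemma uses the red letters to change the rule of the blue ones. It also holds with the colours interchanged.

\begin{lemma}\label{lem:key}
Suppose that red has rule $(P,c)$, where $P$ ends in $RR$ and $c$ is admissible. Let $Q$ be a pattern containing $R$. Say that a word or pattern has \emph{level} $j$ if it has as many letters of each colour as a word of pattern $Q$ after $j$ splittings of red letters.

Let $Q_1$ and $Q_2$ be patterns of level at most $1$, and suppose that blue has rule $(Q_1,c_1)$. Then, for any bounded $c_2\geq1$, an exchange on the blue letters gives them rule $(Q_2,c_2)$.
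\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph whose vertices are the words of level at most $3$. Two words are adjacent if they differ by transposing consecutive letters or by splitting a red letter. This graph has bounded degree. Every word has a red letter to split, and every word of positive level can be reordered and merged. So the words of any one pattern of level at most $3$ are coarsely dense.

It suffices to prove that $\Gamma$ is expanding. Indeed, we can then apply Lemma~\ref{lem:hall} to the map $\ch$ on the blue letters, and to the projection defined on
\[
\{(w,i): w\text{ has pattern }Q_2,\ 1\leq i\leq c_2(w)\}.
\]
The resulting bounded paths in $\Gamma$ split and create only red letters, so Lemma~\ref{lem:exchange} applies.

\medskip

Suppose that $\Gamma$ is not expanding, and take $\nu$ as above. Call a word $(v,h,y)$ \emph{ordered} if $h$ and $y$ are red letters with $\min\supp h<\min\supp y$. Given an ordered word of level at most $2$, write $\ch(y)=(u,y_1,y_2)$. Let it send mass $1/c(u,y_1,y_2)$ to each of the following words, where $h'$ is red:
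\[
(v,h',y_2)\ \text{ with }\ch(h')=(u,h,y_1),\qquad (v,h',y_1)\ \text{ with }\ch(h')=(u,y_2,h).
\]
These words are ordered, have the same level as the sender, and are at bounded distance from it. The union of the supports of the last two letters is unchanged.

A receiving word determines $h$. It is the one of the last two children of $h'$ whose support has the smaller minimum. The position of $h$ tells which of the two cases occurred, so $v,u,y_1,y_2$ are determined too. There remain $c(u,y_1,y_2)$ choices for $y$. Hence every word receives mass at most $1$. The total mass sent by $(v,h,y)$ is
\[
\varphi=\frac{c(u,h,y_1)+c(u,y_2,h)}{c(u,y_1,y_2)}.
\]
Let $E$ be a set of ordered words, of level at most $2$, that sends mass only into itself. If $\varphi\geq\frac43$ on $E$ outside a null set, then \eqref{eq:mtp} gives $\frac43\nu(E)\leq\nu(E)$. So $E$ is null.

Let $E_1$ be the set of ordered words of level $1$. It is coarsely dense, so it is not null. Under (A1) we have $\varphi\geq\frac43$ everywhere, a contradiction.

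Under (A2) we have $\varphi\geq2$ unless $\ch(y)$ is special. If $\ch(y)$ is special, then $y$, $y_1$ and $y_2$ have class $1$, and $\varphi=2$ provided that $h$ has class $1$ as well. Let $E_2$ be the set of ordered words of level $2$ in which the classes of $h$ and $y$ add up to $2$. It sends mass only into itself, and $\varphi\geq2$ on it. So $E_2$ is null.

Now take a word of $E_1$ with $\varphi<2$. Splitting $y$, and transposing $y_1$ and $y_2$ if necessary, takes it into $E_2$. Such words therefore form a null set. Hence $E_1$ is null, again a contradiction.
\end{proof}

\begin{proposition}\label{prop:absorb}
Let $k\geq3$, and let $X$ be a $k$-ary system whose multiplicity function $c$ is admissible. Let $c'$ be either the constant $1$ or a function as in \textup{(A2)}. Then $X$ is equivalent to a $k$-ary system with the same letters and supports, and with multiplicity function $c'$.
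\end{proposition}

\begin{proof}
Colour the letters of $X$ red. For each of them, add a blue copy $x'$ with the same support and with $\ch(x')=(x)$. By Lemma~\ref{lem:elim}, the new system is equivalent to $X$. By an exchange on the red letters, replace the first $k-2$ children of each by their blue copies. By an exchange on the blue letters, give $x'$ the same children as $x$. Now both colours have rule $(P,c)$, where $P=B^{k-2}R^2$.

Let $P'=R^3B^{2k-4}$. This pattern has level $1$ with respect to $Q=P$ and red splittings. Since $k\geq3$, it ends in $BB$, and $P$ contains $B$. Note also that $c'$ depends only on classes, so it makes sense on coloured words. We apply Lemma~\ref{lem:key} three times, always with $Q=P$.
\begin{enumerate}
\item Using the red rule $(P,c)$, change the blue rule to $(P',1)$.
\item Using the blue rule $(P',1)$, change the red rule to $(P,c')$.
\item Using the red rule $(P,c')$, change the blue rule to $(P,c')$.
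\end{enumerate}
The two colours have the same rule again. So there is a bijection $\beta$ from blue letters to red letters with $\ch(\beta b)=\ch(b)$, and it preserves supports. By one more exchange, set $\ch(b)=(\beta b)$ for every blue $b$. Then eliminate the blue letters. The result is $k$-ary, with multiplicity function $c'$.
\end{proof}

\section{Quasi-isometries}\label{sec:qi}

Theorem~\ref{thm:main} will follow from this case of it.

\begin{theorem}\label{thm:step}
Let $d\geq2$, and let $q>d$ be a multiple of $d$ with the same prime divisors. Put $n=d+1$ and $m=q+1$. If $r\equiv s\pmod d$, then $G_{n,r}$ and $G_{m,s}$ are quasi-isometric.
\end{theorem}

The idea is to give each $n$-ary subtree a class $a$ modulo $q$, and to rewrite it as $a$ subtrees of class $1$. Once only class $1$ is left, every splitting has arity $1$ modulo $q$. For example, if $d=2$ and $q=4$, the possible classes are $1$ and $3$. A subtree of class $3$ made of nine pieces of class $3$ is rewritten as three subtrees of three pieces each. This rewriting makes the multiplicities uneven. We therefore begin by making one kind of multiplicity very large, so that condition (A1) holds at the end.

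\subsection{Proof of Theorem~\ref{thm:step}}

\noindent\textbf{Step 1: classes.} Start with the Cantor system $J_{n,r}$. Give the $r$ copies of $\CC_n$ the values $s-r+1,1,\dots,1$ in $\mathbb Z/q$. Whenever a cone has value $a$, give its $n$ subcones the values $a-d,1,\dots,1$. This defines a finitely additive function $\kappa$ with $\kappa(\CC)=s$.

Every cone has class $1$ modulo $d$. The support of a letter is a disjoint union of $1+jd$ cones for some $j$, so it too has class $1$ modulo $d$. As $q$ and $d$ have the same prime divisors, \emph{the class of every letter is a unit of $\mathbb Z/q$}.

Let $C\geq1$ be an integer, to be chosen in Step 6. By Proposition~\ref{prop:absorb}, $J_{n,r}$ is equivalent to an $n$-ary system $X$ with the same letters and the following multiplicities. The special words, whose letters have classes $(1-d,1,\dots,1)$, have multiplicity $C$. All other words of length $n$ have multiplicity $1$.

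Let $A$ be the set of letters of class $1$. If $x\notin A$, then $\ch(x)$ is not special, so it has multiplicity $1$.

\medskip
\noindent\textbf{Step 2: lengthening the splittings outside $A$.} Put $N=q^3$. We claim that there is a function $\ell\colon X\to\{1,\dots,N-1\}$ with the following property. If $\Sigma(x)$ is the sum of $\ell$ over the children of $x$, then
\[
\ell(x)=\begin{cases}\Sigma(x)&\text{if }x\notin A\text{ and }\Sigma(x)<N,\\ 1&\text{otherwise.}\end{cases}
\]
Children have strictly smaller supports than their parent. So any finite set of these conditions can be satisfied, by defining $\ell$ on children before parents. The claim follows by compactness.

Let $U$ be the set of letters $x\notin A$ with $\Sigma(x)<N$, and let $M=X\setminus(A\cup U)$. Along a chain of successive children in $U$, the function $\ell$ strictly decreases. We can therefore eliminate $U$, and we obtain a system $X_1$ on $A\sqcup M$. In $X_1$, a letter $x$ has $\Sigma(x)$ children. Thus all letters have fewer than $nN$ children, and the letters of $M$ have at least $N$.

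\medskip
\noindent\textbf{Step 3: merging words of class $1$.} We claim that a word $w$ of $X_1$ of class $1$ can be turned into a single letter of $A$ by crossings and by mergings that create only letters of $A$. The number of moves is bounded in terms of $|w|$.

The length of $w$ is $1$ modulo $d$. Suppose first that $|w|<N$. Working in $X$, repeatedly merge the first $n$ letters until one letter is left. By induction, each letter created has $\Sigma$ at most the number of letters of $w$ merged so far. So it lies in $A\cup U$, and the last one lies in $A$. In $X_1$, this is a sequence of mergings that create letters of $A$.

If $|w|\geq N$, then at least $q^2$ letters of $w$ have a common class $b$. Since $b$ is a unit, there is $g$ with $2\leq g\leq q+1$ and $gb=1$. Bring $g$ of these letters together and merge them by the first case. This shortens $w$, and the claim follows by induction.

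\medskip
\noindent\textbf{Step 4: removing the other classes.} Let $z\in M$, and represent its class by $a\in\{2,\dots,q\}$. At least $q^2$ of its children have a common class $b$. Choose $g$ with $1\leq g\leq q$ and $gb=1$, and set aside $a-1$ disjoint groups of $g$ such children. Each group has class $1$. The remaining children form a non-empty group, which also has class $1$.

By Step 3, boundedly many moves turn $\ch(z)$ into a word of $a$ letters of $A$, and these moves neither split nor create letters of $M$. Perform this exchange for all $z\in M$. The letters of $M$ now have all their children in $A$, so we can eliminate $M$.

We obtain a system $X_2$ on $A$. All its letters have class $1$ and more than one child. Hence each has $1+jq$ children for some $j\geq1$.

\medskip
\noindent\textbf{Step 5: reaching arity $m$.} Let $u$ be a word in $A$ of length $1+jd\leq m$, with $j\geq1$. Working in $X$, repeatedly merge its first $n$ letters, and call the resulting letter $[u]$. If the last merging is not unique, fix a choice. The letters created have classes $1+d,1+2d,\dots,1+jd$, and their values of $\Sigma$ are at most $m<N$.

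If $|u|<m$, all these letters lie in $U$. If $|u|=m$, all but the last lie in $U$. In that case $[u]\in A$, and its word of children in $X_2$ is exactly $u$.

Now make an exchange on the letters of $X_2$ with more than $m$ children. In the word of children, repeatedly replace the first $m$ letters $u$ by $[u]$, until the length is $m$. The letters $[u]$ have $m$ children, so Lemma~\ref{lem:exchange} applies. The result is an $m$-ary system $X_3$ on $A$. Let $c$ be its multiplicity function.

\medskip
\noindent\textbf{Step 6: estimating $c$.} Fix a word $w=(u,x_2,\dots,x_n)$ of length $m$ in $A$, where $|u|=m-d$. We count the letters $x$ whose word of children in $X_3$ is $w$. There are two kinds.

Suppose first that the children $(y_1,\dots,y_n)$ of $x$ in $X$ form a special word. Steps 2 and 4 replace $y_1$ by a word in $A$ that depends only on $y_1$, and they leave $y_2,\dots,y_n$ alone. As $y_1$ has class $1-d$, that word has length $m-d+jq$ for some $j\geq0$. The mergings of Step 5 take place inside it, and they reduce it to a word $\lambda(y_1)$ of length $m-d$. So the children of $x$ in $X_3$ are $(\lambda(y_1),y_2,\dots,y_n)$.

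The number of letters $x$ of this kind is therefore $C\,e(u)$, where $e(u)$ is the number of letters $y_1$ of class $1-d$ with $\lambda(y_1)=u$. We have $e(u)\geq1$, because $[u]$ is such a letter.

Suppose next that the children of $x$ in $X$ do not form a special word. Steps 2, 4 and 5 give a sequence of moves in $X$ from $x$ to $w$, whose length is bounded in terms of $q$ alone. The only letters that it splits are $x$ and letters outside $A$. So every merging in the reverse sequence is applied to a word of multiplicity $1$. The number of such sequences starting at $w$ is bounded by a constant $C_1$ that depends only on $q$, and not on $C$.

Altogether,
\[
C\,e(u)\leq c(u,x_2,\dots,x_n)\leq C\,e(u)+C_1.
\]
Choose $C=2C_1$. Since $d\geq2$, the word $u$ does not involve the last two letters of $w$. Hence $c$ satisfies (A1).

\medskip
\noindent\textbf{Step 7: conclusion.} By Proposition~\ref{prop:absorb}, $X_3$ is equivalent to a Cantor system $Y$ of arity $m$, all of whose letters have class $1$. Composing the equivalences, we get an equivalence between $J_{n,r}$ and $Y$.

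Let $w$ be the word of $J_{n,r}$ formed by the $r$ inclusions of $\CC_n$ in $\CC$. The word $\Phi w$ has support $\CC$, so its length $s'$ satisfies $s'\equiv\kappa(\CC)\equiv s\pmod q$. By Proposition~\ref{prop:qi}, $G_{n,r}$ is quasi-isometric to $G_{m,s'}\cong G_{m,s}$. \qed

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}

Let $\rho$ be the product of the primes dividing $n-1$. In the setting of Theorem~\ref{thm:main}, we have $r\equiv s\pmod\rho$. If $m-1=\rho$, then $G_{m,s}\cong G_{\rho+1,r}$. Otherwise $\rho\geq2$, and Theorem~\ref{thm:step} with $d=\rho$ and $q=m-1$ shows that $G_{m,s}$ is quasi-isometric to $G_{\rho+1,r}$. The same argument applies to $G_{n,r}$. Finally, quasi-isometric non-amenable finitely generated groups are bi-Lipschitz equivalent \citep{Whyte}. This proves Theorem~\ref{thm:main}.

If $n\geq3$, the groups $V_{\rho^k+1,r}$, for $k\geq1$, are all quasi-isometric to $V_{n,r}$. The commutator subgroup of each is its smallest subgroup of finite index. These subgroups are pairwise non-isomorphic by the theorem of Higman and Pardo recalled in the introduction, so the groups are pairwise non-commensurable. They are finitely presented, and they are simple when the arity is even \citep{Higman}. The same theorem shows that the commensurability class of $V_{\rho+1,r}$ depends only on $\rho$ and $\gcd(r,\rho)$. This proves Corollary~\ref{cor:main}. \qed

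\subsection{The condition on prime divisors}

The hypothesis on primes was used only to know that classes are units. It cannot be removed from our construction.

\begin{proposition}\label{prop:sharp}
If a Cantor system $X$ of arity $n\geq2$ is equivalent to a Cantor system $Y$ of arity $m\geq2$, then $n-1$ and $m-1$ have the same prime divisors.
\end{proposition}

\begin{proof}
By symmetry, suppose that a prime $p$ divides $m-1$ but not $n-1$. For a letter $x$ of $X$, let $\omega(x)$ be the length of $\Phi(x)$ modulo $p$. Isomorphic words of $Y$ have the same length modulo $p$. So $\omega(x)$ is the sum of $\omega$ over the children of $x$. Let $W_j$ be the set of letters on which $\omega$ vanishes, and on whose first $j$ generations of descendants it vanishes too.

By splitting, we find arbitrarily long words whose letters all have the same value of $\omega$. Choose $g\equiv1\pmod{n-1}$ divisible by $p$. Merging such letters in groups of $g$ gives arbitrarily long words in $W_0$. Merging $n$ letters of $W_j$ gives a letter of $W_{j+1}$, so every $W_j$ is non-empty.

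A move takes a word in $W_{j+1}$ to a word in $W_j$. Since the family $\eta_x$ is bounded, there is a letter $x$ such that $\omega$ vanishes on all letters of $\Psi\Phi(x)$. Let $y$ be a letter of $\Phi(x)$. Then $\Psi(y)$ is a subword of $\Psi\Phi(x)$, so the length of $\Phi\Psi(y)$ is $0$ modulo $p$. But $\Phi\Psi(y)$ is isomorphic to $y$, so its length is $1$ modulo $p$. This is a contradiction.
\end{proof}

\noindent
We expect this obstruction to apply to all quasi-isometries.

\bigskip
\noindent\textbf{Conjecture.} If $G_{n,r}$ and $G_{m,s}$ are quasi-isometric, then $n-1$ and $m-1$ have the same prime divisors.

\bigskip
To deduce this from the argument above, one would need to show that an arbitrary quasi-isometry takes subtrees to bounded collections of subtrees. We have not been able to prove this. We also leave open the case of $BV_{n,r}(H)$ for non-central $H$, whose recursive braids need not be compatible with our regrouping of strands.

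\end{document}
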